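# Global regularity of wave maps on curved (1+2)-dimensional spacetimes. Large energy case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth wave map from any smooth globally hyperbolic (1+2)-dimensional spacetime into a closed manifold can break down only by concentrating a harmonic sphere. Hence wave maps into hyperbolic targets are globally smooth for all smooth data, with no symmetry or size condition. For maps $\mathbb R\times\mathbb H^2\to\mathbb H^2$ this is the global regularity part of a conjecture of Lawrie, Oh and Shahshahani. We first bound the energy flux between frequencies for solutions of small energy. Applied in Lorentz boosted frames, this bound excludes concentration along the light cone at any energy.

## 1. Introduction

Let $(\mathcal M,\mathbf g)$ be a Lorentzian manifold of dimension $1+2$, and let $N\subset\mathbb R^{n_0}$ be an isometrically embedded closed manifold. Wave maps are the critical points of $\int\mathbf g^{\alpha\beta}\partial_\alpha\phi\cdot\partial_\beta\phi\,\mathrm{dvol}_{\mathbf g}$, that is, the solutions of
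$$\Box_{\mathbf g}\phi\perp T_\phi N. \tag{1.1}$$
The equation is energy critical. Curved backgrounds occur in general relativity, where the vacuum equations with a spacelike Killing field reduce to a wave map into $\mathbb H^2$ coupled to a (1+2)-dimensional metric.

On Minkowski space, symmetric solutions were treated by Christodoulou, Tahvildar-Zadeh [CT], Shatah, Tahvildar-Zadeh [ShT] and Struwe [Str]. Small energy regularity is due to Tao [T1], Krieger [K] and Tataru [Tt2], following Tataru [Tt1]. The large energy problem was solved by Sterbenz, Tataru [ST1, ST2], Krieger, Schlag [KS] and Tao [T3]. Each of these three proofs uses an induction on energy.

Much less is available on curved spacetimes. Gavrus, Jao, Tataru [GJT] proved local well-posedness in $H^s$ for $s>1$ and left the critical problem open. For maps $\mathbb R\times\mathbb H^2\to\mathbb H^2$, Lawrie, Oh, Shahshahani obtained global regularity in the equivariant class [LOS1]. They conjectured that arbitrarily large compactly supported perturbations of finite energy harmonic maps exist globally and scatter; see [LOS2] and [LMZ, Conjecture 1.1]. Li, Ma, Zhao [LMZ] and Li [L] treated perturbations that are small in $H^2\times H^1$.

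We solve the regularity problem for all smooth data on all smooth globally hyperbolic backgrounds. Let $m$ be the Minkowski metric.

**Definition 1.1.** A wave map $\phi$ *bubbles* at $q$ if the following holds in coordinates with $\mathbf g(q)=m$. There are $z_n\to q$, $r_n\to0$ and $c>0$ such that $\phi(z_n+r_n\cdot)$ converges in $H^1_{\rm loc}((-c,c)\times\mathbb R^2)$ to a Lorentz transform of a nonconstant finite energy harmonic map $\mathbb R^2\to N$.

Such a harmonic map extends to a harmonic sphere [SU].

**Theorem 1.1.** *Let $(\mathcal M,\mathbf g)$ be a smooth globally hyperbolic spacetime of dimension $1+2$, and let $\Sigma$ be a smooth spacelike Cauchy hypersurface. For any smooth Cauchy data on $\Sigma$, either (1.1) has a smooth solution on all of $\mathcal M$, or the maximal smooth solution bubbles at some point.*

**Corollary 1.2.** *The solution is global and smooth in each of the following cases.*

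(a) *The target is a closed manifold without nonconstant harmonic spheres, or a Riemannian cover of one. This includes $\mathbb H^n$ and all closed manifolds of nonpositive sectional curvature.*

(b) *$\mathcal M=\mathbb R\times\Sigma$ is the product with a complete surface, and the energy is less than the least energy of a nonconstant harmonic sphere in $N$.*

**Remark 1.1.** Part (a) gives the global existence asserted in the conjecture above, for smooth data. We make no claim about the behavior as $t\to\infty$. The threshold in (b) cannot be raised in general [KST].

The proof has three ingredients.

The first is a scale invariant quadrilinear null form estimate for variable coefficients. It uses plane waves and characteristic energy as in [Tt1, GJT], and a $U^2\times V^2$ bilinear estimate whose flat counterpart is due to Candy, Herr [CH].

The second is a variant of Tao's caloric gauge [T2], which is also the gauge of [LMZ]. We replace the heat flow by a spacetime mollification. In this gauge the energy flux across a frequency is controlled by the energy near that frequency, in the spirit of Constantin, E, Titi [CET].

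The third is the treatment of large energy. The Morawetz and compactness argument of [ST2] shows that, without a bubble, the concentrating energy travels along the light cone. Its mean logarithmic frequency must then grow by $\log2$ whenever the distance to the tip is halved. But each narrow sector of the cone has small energy in a boosted frame, where the flux estimate forbids this growth. This argument replaces the energy dispersion theorem of [ST1].

Section 2 states the small energy estimates and introduces the function spaces. Section 3 constructs the gauge, Section 4 treats the master equation, and Section 5 closes the bootstrap. Theorem 1.1 is proved in Section 6 and the remaining linear estimates in Section 7.

We write $z=(t,x)$, $\partial$ for the spacetime gradient, $B_r$ for balls in $\mathbb R^3$, $L^pL^q=L^p_tL^q_x$, and $\|\cdot\|_2$ for the spacetime $L^2$ norm. For a kernel $K$ put $K_s=s^{-3}K(\cdot/s)$. A *mollifier* is an even real $\chi\in C_c^\infty(B_{1/4})$ with $\hat\chi(\xi)=1+O(|\xi|^4)$.

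## 2. Preliminaries

### 2.1 The small energy estimates

Put $g^{\alpha\beta}=|\det\mathbf g|^{1/2}\mathbf g^{\alpha\beta}$, raise indices with $g$, and set $\Box=\partial_\alpha g^{\alpha\beta}\partial_\beta$ and $Q(a,b)=g^{\alpha\beta}\partial_\alpha a\,\partial_\beta b$. For a compactly supported vector field $X$ define
$$T[u]=du\otimes du-\tfrac12|du|_{\mathbf g}^2\,\mathbf g,\qquad \Phi(u,X)=-\int T[u]\cdot\nabla X\,\mathrm{dvol}_{\mathbf g}=\int\Box u\cdot Xu\,dz .$$
Thus $\Phi(\phi,X)=0$ for wave maps. Fix a large integer $k_0$. Until Section 6, $\phi$ is a smooth wave map near $\overline{B_{30}}$, the coefficients are extended to $\mathbb R^3$, and
$$\|g-m\|_{C^{k_0}}+\|\partial\phi\|_{L^\infty L^2(B_{30})}\le\epsilon\ll1. \tag{H}$$

Let $\mathsf b_s(z)$ be the root mean square distance on $B(z,s)$ from $\phi$ to the affine functions. With $\gamma=\frac1{10}$, define a frequency envelope in the sense of [T1]:
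$$d(s)=s^\gamma\|\partial\phi\|_{L^2(B_{20})}+\sup_{0<s'\le1}\min\Big(\frac s{s'},\frac{s'}s\Big)^{\gamma}\frac{\|\mathsf b_{s'}\|_{L^2(B_{20})}}{s'},\qquad 0<s\le1 .$$
A Littlewood–Paley piece $\phi_\lambda$ contributes $O(\min(\lambda s,(\lambda s)^{-1}))\|\partial\phi_\lambda\|_2$ to $s^{-1}\|\mathsf b_s\|_2$. Hence
$$d(s')\le\max\Big(\frac s{s'},\frac{s'}s\Big)^\gamma d(s),\qquad \sup d^2+\int_0^1d^2\,\frac{ds}s\lesssim\|\partial\phi\|_{L^2(B_{30})}^2. \tag{2.1}$$

**Proposition 2.1.** *Assume* (H). *Let $\chi^1$ and $\chi=\chi^1*\chi^1$ be mollifiers. For $0<s<\frac12$ and $X$ supported in $B_1$,*
$$\|\phi-\chi_s*\phi\|_{L^4L^\infty(B_1)}\lesssim\epsilon s^{1/4}, \tag{2.2}$$
$$|\Phi(\phi-\chi_s*\phi,X)|\lesssim(\epsilon+s^{1/2})\,d(s)^2\,\|X\|_{C^{k_0}}. \tag{2.3}$$

### 2.2 Function spaces

We use the Hilbert space valued spaces $U^2\subset V^2$ of [HHK, Section 2]. The atoms of $U^2$ are step functions whose values have square sum 1, and $V^2$ consists of right continuous functions of bounded quadratic variation. We need three facts from that reference.

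- $\dot B^{1/2}_{2,1}\subset U^2$ and $V^2\subset\dot B^{1/2}_{2,\infty}$.
- $\|F\|_{U^2}\sim\sup_{\|G\|_{V^2}\le1}|\int\langle F',G\rangle\,dt|$ for $F\in C^1_c$.
- A unit vector of $V^2$ is a sum over $j\ge0$ of step functions with $O(4^j)$ steps and supremum $O(2^{-j})$.

Let $\mathcal H^j$ be the space of solutions of $\Box v=0$ with data in $H^j\times H^{j-1}$. Let $\mathcal H_\lambda$ have the norm $\|v\|_{\mathcal H^0}+\lambda^{-6}\|v\|_{\mathcal H^6}$. A *profile* of a function $u$ is a map $F:\mathbb R\to\mathcal H^0$, vanishing for $|t|\ge10$, with $u(t,x)=F(t)(t,x)$. Let $\|u\|_U$ and $\|u\|_V$ be the infima of the $U^2$ and $V^2$ norms of its profiles. For $\lambda\ge1$ set
$$\|u\|_{U_\lambda}=\sum_{k\le12}\lambda^{-k}\|\partial^ku\|_U,\qquad \|u\|_{V_\lambda}=\sum_{k\le12}\lambda^{-k}\|\partial^ku\|_V .$$
Norms on a ball are restriction norms.

**Lemma 2.2.** *Let $u$ be supported in $B_8$, and let $s=1/\lambda\le1$.*

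(a) *If $u$ is smooth, then $\|u\|_U\lesssim\|u\|_2^{1/2}\|u\|_{H^1}^{1/2}$ and $\|\partial u\|_U\lesssim\sup_{\|v\|_V\le1}|\langle\Box u,v\rangle|$.*

(b) *Multiplication by a smooth function, and convolution with $K_s$ for $K\in C_c^\infty(B_1)$, are bounded on $U$ and $V$ uniformly in $s$. For $|y|\le s$ we have $\|u(\cdot-y)\|_V\lesssim\|(1-s^2\Delta_x)u\|_V$.*

(c) *If $\|u\|_{V_\lambda}\le1$, then $u$ has a profile bounded in $V^2(\mathcal H_\lambda)$, and likewise for $U$. Let $u^\sigma$ be obtained by mollifying this profile at time scale $1/\sigma$, where $1\le\sigma\le\lambda$. For $k\le2$,*
$$\|\partial_x^k\Box u\|_2\lesssim\lambda^{k+3/2},\quad \|\partial_x^k\Box u^\sigma\|_2\lesssim\lambda^{k+1}\sigma^{1/2},\quad \|\partial_x^k\partial(u-u^\sigma)\|_2\lesssim\lambda^{k+1}\sigma^{-1/2}. \tag{2.4}$$

*Proof.* Suppose an operator $L$ sends free waves $v$ to functions whose Cauchy data, together with the pair $(0,\Box Lv)$, are bounded in a given energy norm for $|t|\le10$. Let $M(t)v$ be the free wave that has the data of $Lv$ at time $t$. Then $M(t)$ is Lipschitz in $t$, so $F\mapsto MF$ is bounded on $U^2$ and $V^2$.

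Put $J=(1-s^2\Delta_x)^{-1}$. The usual commutator bounds show that this principle applies to smooth multiplication, to $\partial:\mathcal H^1\to\mathcal H^0$, and to $J^3:\mathcal H^0\to\mathcal H_\lambda$. It also applies to $v\mapsto(Jv)(\cdot-y)$ for $|y|\le s$, since the translation changes $g$ by $O(s)$. As $K_s*u=((1-\Delta_x)K)_s*Ju$, we obtain (b) and the first assertion of (c).

For the first bound in (a), take the profile with data $(u(t),0)$ at time $t$. It satisfies $\|F\|_{L^2}\lesssim\|u\|_2$ and $\|F'\|_{L^2}\lesssim\|u\|_{H^1}$. For the second, let $F(t)\in\mathcal H^1$ have the Cauchy data of $u$ at time $t$. The conserved symplectic form identifies $\mathcal H^0$ with the dual of $\mathcal H^1$, and it pairs $F'(t)$ with $v$ to give $\int\Box u\,v\,dx$. Now apply duality and take $L=\partial$.

The embedding $V^2\subset\dot B^{1/2}_{2,\infty}$ gives
$$\|F-F^\sigma\|_{L^2}+\sigma^{-1}\|\partial_tF^\sigma\|_{L^2}+\sigma^{-2}\|\partial_t^2F^\sigma\|_{L^2}\lesssim\sigma^{-1/2}. \tag{2.5}$$
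This proves the second bound in (2.4), and also $\|\partial_x^k(u-u^\sigma)\|_2\lesssim\lambda^k\sigma^{-1/2}$ for $k\le6$.

Truncating a fundamental solution of $\partial_t^4$ writes $u$ as a sum of two terms $k*_tu'$. Here $u'$ is $u$ or $\lambda^{-4}\partial_t^4u$, and $k$ is a $C^2$ kernel at scale $1/\lambda$. The identity
$$\Box(k*u')=\Box\big(k*(u'-u'^\lambda)\big)+k*\Box u'^\lambda+[\Box,k*]u'^\lambda$$
gives the first bound. For the third, solve for $\partial_t^2(u-u^\sigma)$ in terms of $\Box(u-u^\sigma)$ and interpolate. ∎

Call $h$ *admissible* if it is supported in $B_9$, is bounded, and satisfies $\|h(\cdot+y)-h\|_{L^4L^\infty}\lesssim|y|^{1/4}$. The next result is proved in Section 7.

**Proposition 2.3.** *Consider functions supported in $B_8$. If $4/p+2/q=1$, then*
$$\|u\|_{L^pL^q}\lesssim\lambda^{3/p}\|u\|_{V_\lambda}, \tag{2.6}$$
*and $\lambda^{-1}\partial u$ obeys the same bound. If $h$ is admissible and $a,a',b,b'$ are unit vectors of $U_\mu,V_{\mu'},U_\nu,V_{\nu'}$ respectively, then*
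$$\Big|\int h\,aa'\,Q(b,b')\,dz\Big|\lesssim\mu^{3/4}\mu'^{1/4}\nu^{5/4}\nu'^{3/4}\Big(1+\frac{\nu+\nu'}{\mu+\mu'}\Big). \tag{2.7}$$

## 3. The gauge

Assume (H) and fix any mollifier $\chi$. Let $\pi$ be a smooth compactly supported map that equals the nearest point projection near $N$. Let $p\in N$ be nearest to the mean of $\phi$ on $B_{20}$. Choose $\eta(s)$ equal to 1 on $[0,\frac12]$ and to 0 near $s=1$. On $[0,1]\times B_{10}$ define
$$\bar\phi=p+\eta(s)(\chi_s*\phi-p),\qquad\tilde\phi=\pi(\bar\phi).$$

For $s<\frac12$ let $\mathsf o_s(z)$ be the root mean square oscillation of $\phi$ on $B(z,s)$. For $s\ge\frac12$ let $\mathsf o_s=\|\partial\phi\|_{L^2(B_{20})}$. By Poincaré's inequality,
$$\mathsf o_s\lesssim\epsilon,\qquad\|\mathsf o_s\|_{L^\infty L^2}\lesssim\epsilon s,\qquad\|\mathsf o_s\|_2\lesssim s\,d(1). \tag{3.1}$$
Thus $\tilde\phi$ is a smooth homotopy in $N$ from $\phi$ to $p$.

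Let $e$ be the orthonormal frame along $\tilde\phi$ that is constant at $s=1$ and parallel in $s$. A dot will denote $s\partial_s$. Define
$$\psi_\alpha=e^T\partial_\alpha\tilde\phi,\quad A_\alpha=e^T\partial_\alpha e,\quad w(s)=-\int_s^1e^T\partial_s\tilde\phi\,ds',\quad r_\alpha=\psi_\alpha-\partial_\alpha w,\quad w_0=w(0).$$
The fields $\psi,A,w,r$ vanish at $s=1$. Let $\mathcal R$ be the curvature tensor in the frame $e$. The torsion and curvature identities read
$$\dot\psi_\alpha=\partial_\alpha\dot w+A_\alpha\dot w,\qquad\dot r_\alpha=A_\alpha\dot w,\qquad\dot A_\alpha=\mathcal R(\dot w,\psi_\alpha). \tag{3.2}$$

Let $\mathsf D=s(\partial_s,\partial)$. Write $f=\mathcal O(\mathsf m)$ if $|\mathsf D^kf(s,z')|\lesssim_k\mathsf m_s(z)$ for all $k\ge0$ and $|z'-z|\le s/4$. Put
$$\mathsf a_s=\mathsf o_s^2+\int_s^1\frac s{s'}\mathsf o_{s'}^2\frac{ds'}{s'},\qquad \mathsf r_s=\mathsf a_s\mathsf o_s+\int_s^1\Big(\frac s{s'}\Big)^2\mathsf a_{s'}\mathsf o_{s'}\frac{ds'}{s'},\qquad \mathsf l_s=\int_0^s|\dot w|\frac{ds'}{s'} .$$
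Clearly $\mathsf D\tilde\phi=\mathcal O(\mathsf o)$. The tangential part of $\mathsf De$ is $(0,s\,eA)$, and its normal part is the second fundamental form applied to $(\mathsf D\tilde\phi,e)$. Integrating (3.2) from $s=1$ and inducting on the number of derivatives, we get
$$\dot w,\ s\psi=\mathcal O(\mathsf o),\qquad sA=\mathcal O(\mathsf a),\qquad\mathsf De=\mathcal O(\mathsf o+\mathsf a),\qquad s\,\mathsf Dr=\mathcal O(\mathsf r). \tag{3.3}$$

For $s<\frac12$, the normal vector $\bar\phi-\tilde\phi$ equals $\chi_s*\pi(\phi)-\pi(\chi_s*\phi)$. This expression is unchanged if we subtract from $\pi$ its first order Taylor polynomial at the local mean of $\phi$. Hence
$$\bar\phi-\tilde\phi=\mathcal O(\mathsf o^2). \tag{3.4}$$

We next show that $w(s)$ is the linear mollification of $w_0$, up to a cubic error. Set
$$R=w(s)-\chi_s*w_0,\qquad \Omega_s(z)=\mathsf r_s(z)+s^{-3}\int_{B(z,s/4)}\big(\mathsf a_s(z)+\mathsf l_s(z')^2\big)\big(\mathsf o_s(z)+\mathsf l_s(z')\big)\,dz' .$$

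**Lemma 3.1.** *For $s<\frac12$ we have $|\mathsf D^kR|\lesssim_k\Omega_s$. Moreover, for each $(s,z)$ there is an affine function $l$ with*
$$s^{-3}\int_{B(z,s/4)}|w_0-l|\lesssim\mathsf b_s+\Omega_s,\qquad|\partial l|\lesssim s^{-1}\mathsf o_s+|r| .$$

*Proof.* Fix $(s_0,z_0)$, and let $e_0=e(s_0,z_0)$ and $E=I-e_0^Te$. Define
$$Z=w-e_0^T\tilde\phi+r_\alpha(s_0,z_0)z^\alpha+\text{const},\qquad Z(s_0,z_0)=0 .$$
Then
$$\dot Z=E\dot w,\qquad\partial_\alpha Z=E\psi_\alpha-\big(r_\alpha-r_\alpha(s_0,z_0)\big),\qquad\mathsf DE=-(0,sA)+(e-e_0)^T\mathsf De .$$
On $\{s_0\}\times B(z_0,s_0/4)$, (3.3) gives $|\mathsf D^kE|\lesssim\mathsf a$ and then $|\mathsf D^kZ|\lesssim\mathsf r$.

Now decrease $s$ at a fixed $z'$ in this ball. Since $|\dot e|\lesssim|\dot w|$, we have $|E|\lesssim\mathsf a+\mathsf l_{s_0}(z')^2$ along the way. Hence the mean of $|Z(0,\cdot)|$ on the ball is $O(\Omega)$. The second assertion follows by approximating $\phi$ with an affine function.

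Convolution with $\chi_s$ preserves affine functions, and $e^T(\tilde\phi-\bar\phi)=0$. Therefore
$$R=Z(s)-\chi_s*Z(0)+(e_0-e)^T(\tilde\phi-\bar\phi).$$
With (3.4), this proves the first assertion. ∎

## 4. The master equation

The wave tension field $\mathfrak W=e^T\Box\tilde\phi$ is
$$\mathfrak W=\Box w+\mathcal N,\qquad\mathcal N=\partial_\alpha r^\alpha+A_\alpha\psi^\alpha .$$
It vanishes at $s=0$. By (3.2), the master equation is therefore
$$\Box w_0=\int_0^1\dot{\mathcal N}\,\frac{ds}s,\qquad \dot{\mathcal N}=\partial_\alpha(A^\alpha\dot w)+A^\alpha\partial_\alpha\dot w+A^\alpha A_\alpha\dot w+\mathcal R(\dot w,\psi_\alpha)\psi^\alpha. \tag{4.1}$$

In this section we make the bootstrap assumption
$$\|\dot w(s)\|_{U_{1/s}(B_7)}\le s\,c(s),\qquad c=\Lambda d,\quad\Lambda\ge1,\quad\Lambda^2\epsilon\le1. \tag{4.2}$$
Put $\delta=\Lambda\epsilon$, so that $\sup c^2+\int c^2\,ds/s\lesssim\delta^2$. We use the slow variation (2.1) without comment when integrating over scales.

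**Lemma 4.1.** *On $B_5$ we have*
$$\|\mathsf o_s\|_{L^4L^\infty}+\|\mathsf l_s\|_{L^4L^\infty}\lesssim s^{1/4}c(s),\qquad\|\Omega_s\|_2\lesssim\delta s^{3/2}c(s). \tag{4.3}$$
*The following also hold, and remain true when $(s\partial)^k$ is applied to the fields:*
$$\begin{gathered}\|A\|_{L^2L^\infty}\lesssim\delta^2s^{-1/2},\quad\|A\|_{L^{12/5}L^6}\lesssim\delta^2s^{-1/4},\quad\|r\|_{L^{4/3}L^\infty}\lesssim\delta^2s^{-1/4}c(s),\\ \|\psi\|_{L^4L^\infty}\lesssim\delta s^{-3/4},\qquad\|\psi\|_{L^6L^6}+\|\partial w\|_{L^6L^6}\lesssim\delta s^{-1/2};\end{gathered}\tag{4.4}$$
$$\dot w=s\sum_\alpha\partial_\alpha\hat w_\alpha+R',\qquad\|\dot w\|_{U_{1/s}}+\|\hat w\|_{U_{1/s}}\lesssim s\,c(s),\qquad\|R'\|_2\lesssim s^{3/2}c(s). \tag{4.5}$$
*After a cutoff to $B_4$, the coefficients $(s\partial)^k\mathcal R(s)$ are uniformly admissible.*

*Proof.* By (2.6) and (4.2), $\|\mathsf l_s\|_{L^4L^\infty}\lesssim s^{1/4}c$. Since $|sA|\lesssim1$, (3.2) also gives $\|\psi(s)\|_{L^4L^\infty}\lesssim s^{-3/4}c$. Joining $\phi(z)$ to $\phi(z+y)$ through the level $s$, we get
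$$\|\phi(\cdot+y)-\phi\|_{L^4L^\infty(B_6)}\lesssim s^{1/4}c(s),\qquad|y|\le s. \tag{4.6}$$
This bounds $\mathsf o_s$, and hence $\|\mathsf a_s\|_{L^2L^\infty}\lesssim s^{1/2}c^2$. By (3.1), $\|\mathsf o_s+\mathsf l_s\|_{L^\infty L^2}\lesssim\epsilon s$. These two bounds give the estimate for $\Omega_s$. Interpolation gives $\|\mathsf o_s\|_{L^6L^6}\lesssim\delta s^{1/2}$, and (4.4) follows from (2.6), (3.2), (3.3) and Hölder's inequality.

Let $K\in C_c^\infty(B_{1/4})$ satisfy $\hat K=O(|\xi|^2)$. Then $K$ is a sum of second derivatives of test functions, so Lemma 2.2(b) gives
$$\|K_s*\dot w(s')\|_U\lesssim\min(1,s/s')^2s'c(s').$$
Integrating in $s'$ yields $\|K_s*w_0\|_U\lesssim s\,c(s)$.

For $s<\frac12$ we have $\dot w=(s\partial_s\chi_s)*w_0+\dot R$, and the Fourier transform of this kernel vanishes to fourth order. So (4.5) holds with $R'=\dot R$, by Lemmas 3.1 and 2.2(a). For $s\ge\frac12$ take $\hat w=0$.

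Finally, $\mathcal R$ is a smooth function of $(\tilde\phi,e)$. By (3.3), $(s\partial)^k\mathcal R$ is bounded, and for $k\ge1$ it is $O(s^{1/4})$ in $L^4L^\infty$. Also $|\mathcal R(s)-\mathcal R(s')|\lesssim\mathsf l_{s'}$ for $s\le s'$. The first bound treats $|y|\le s$, and also all $y$ when $k\ge1$. When $k=0$ and $s<|y|\le1$, compare with $\mathcal R(|y|)$. ∎

**Proposition 4.2.** *Let $v$ be supported in $B_3$, with $\|v\|_{V_\lambda}+\lambda^{-1}\|\partial v\|_{V_\lambda}\le1$. For $k\le2$,*
$$|\langle(s\partial)^k\dot{\mathcal N}(s),v\rangle|\lesssim\delta^2c(s)\big((\lambda s)^{1/4}+(\lambda s)^{7/4}\big). \tag{4.7}$$

*Proof.* Note that $\|v\|_{L^{12}L^3}+\lambda^{-1}\|\partial v\|_{L^{12}L^3}\lesssim\lambda^{1/4}$.

*Terms that need no null structure.* By Hölder's inequality, $A^\alpha A_\alpha\dot w$ contributes at most
$$\|A\|_{L^2L^\infty}\|A\|_{L^{12/5}L^6}\|\dot w\|_{L^\infty L^2}\|v\|_{L^{12}L^3}.$$
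Replacing both factors $\psi$ by $\partial w$ in the curvature term costs at most
$$\|r\|_{L^{4/3}L^\infty}\|(\psi,\partial w)\|_{L^6L^6}\|\dot w\|_{L^\infty L^2}\|v\|_{L^{12}L^3}.$$
The term $A^\alpha\partial_\alpha R'$ contributes at most $\|A\|_{L^{12/5}L^6}\|\partial R'\|_2\|v\|_{L^{12}L^3}$. All three quantities are $O(\delta^2c(s)(\lambda s)^{1/4})$.

In the other terms, a derivative $s\partial$ that falls on $g$ destroys the null structure but gains a factor $s$. We then place $A$ or $s|\psi|^2$ in $L^{12/5}L^6$, place $v$ or $\partial v$ in $L^{12}L^3$, and place the remaining factor in $L^\infty L^2$. The result is $O(\delta^2c(s)s^{3/4}\lambda^{1/4}(1+\lambda s))$, which is acceptable. Derivatives on the other factors preserve Lemma 4.1, so we may assume $k=0$.

*The curvature term.* Write each $\partial w$ as $-\int_s^1\partial\dot w\,ds'/s'$, and denote the two resulting frequencies by $\nu\le\nu'\le1/s$. Apply (2.7) with $a=\dot w(s)$ and $a'=v$. The integrand is bounded by
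$$(\lambda s)^{1/4}c(s)\,(\nu/\nu')^{1/4}c(1/\nu)\,c(1/\nu').$$
Its integral is $O(\delta^2c(s)(\lambda s)^{1/4})$ by Schur's test.

*The connection terms.* Let $\mu=1/s'$, and let $a',b'$ be unit vectors of $V_{\mu'},V_{\nu'}$, one of them supported in $B_3$. We claim that
$$\Big|\int\dot A^\alpha(s')\,a'\,\partial_\alpha b'\Big|\lesssim c(s')^2\mu'^{1/4}\nu'^{3/4}\Big(1+\frac{\nu'}{\mu+\mu'}\Big), \tag{4.8}$$
and that the same holds with $\dot A_\alpha$ replaced by its scaled derivatives.

Write $\dot A=\mathcal R(\dot w,\partial w)+\mathcal R(\dot w,r)$. In the first part expand $\partial w$ as above. By (2.7), a frequency $\nu\le\mu$ gives the right side of (4.8) with $c(s')^2$ replaced by $(\nu/\mu)^{1/4}c(s')c(1/\nu)$. Integration in $\nu$ gives (4.8) for this part. The second part is $O(c(s')^2)$ in $L^1L^\infty$ and $O(\mu^{-1/4}c(s')^2)$ in $L^{12/11}L^6$. It therefore contributes $O(c(s')^2\nu'\min(1,\mu'/\mu)^{1/4})$. This proves the claim.

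Now use $A=-\int_s^1\dot A\,ds'/s'$. For $\partial_\alpha(A^\alpha\dot w)$, integrate by parts and take $a'=\dot w$, $b'=v$. This gives $\delta^2c(s)(\lambda s)^{3/4}(1+\lambda s)$.

It remains to treat $sA^\alpha\partial_\alpha\partial_\beta\hat w_\beta$. Move $\partial_\beta$ onto the other factors. The term containing $\partial g$ was treated above, and the others gain $s(\mu+\lambda)$. Taking $b'=\hat w$ in (4.8) gives $\delta^2c(s)(\lambda s)^{1/4}(1+\lambda s)$. ∎

## 5. Bootstrap and the energy flux

### 5.1 Closing the bootstrap

Let $K\in C_c^\infty(B_{1/4})$ satisfy $\hat K=\hat K(0)+O(|\xi|^2)$, and let $\mathcal C=[k,K_s*]\partial f$ with $k$ smooth. Integration by parts in the kernel gives, for every affine $l$,
$$|\mathcal C(z)|+s|\partial\mathcal C(z)|\lesssim\|k\|_{C^3}\Big(s^{-3}\int_{B(z,s/4)}|f-l|+s^2|\partial l|\Big). \tag{5.1}$$
Apply this with $k=g-m$ and $f=w_0$. By (3.2) and (4.4), $\|r\|_2\lesssim c(1)\le s^{-\gamma}c(s)$. Hence Lemma 3.1 gives, for $s<\frac12$,
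$$[\Box,K_s*]w_0=\partial_\alpha\mathcal C^\alpha,\qquad\|\mathcal C\|_{L^2(B_3)}+s\|\partial\mathcal C\|_{L^2(B_3)}\lesssim\epsilon s\,c(s). \tag{5.2}$$

**Lemma 5.1.** *Under* (4.2), *$\|\dot w(s)\|_{U_{1/s}(B_1)}\le C_0\,s\,d(s)$, with $C_0$ independent of $\Lambda$.*

*Proof.* For $s\ge\frac12$ this follows from (3.3). Let $s<\frac12$ and $\hat K=O(|\xi|^2)$. Put $u=K_s*w_0$, and take $\zeta\in C_c^\infty(B_2)$ equal to 1 on $B_1$. Then
$$\Box(\zeta u)=[\Box,\zeta]u+\zeta\,\partial_\alpha\mathcal C^\alpha+\zeta\,K_s*\Box w_0 .$$
By Lemma 3.1, (4.3) and (5.2), the first two terms are $O(d+\delta c)$ in $L^2$.

Pair the third term with a unit vector $v\in V$, move the convolution onto $\zeta v$, and insert (4.1). We use (4.7) with $\lambda=1/s$. For $s'\le s$ take $k=0$. For $s'\ge s$ write $K$ as a sum of second derivatives and take $k=2$. The pairing is bounded by
$$\delta^2\int_0^1c(s')\min\Big(\frac{s'}s,\frac s{s'}\Big)^{1/4}\frac{ds'}{s'}\lesssim\delta^2c(s).$$
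Since $\delta c=\Lambda^2\epsilon\,d\le d$, Lemma 2.2(a) gives $\|\partial(\zeta u)\|_U\lesssim d(s)$.

Each $(s\partial)^k\dot w$ is a sum of terms $s\,\partial(K_s*w_0)$ of this type and of $(s\partial)^k\dot R$. The last term is $O(\delta s\,c)$ in $U$ by (4.3) and Lemma 2.2(a). ∎

**Lemma 5.2.** *Assumption* (4.2) *holds with a fixed $\Lambda$ if $\epsilon$ is small.*

*Proof.* We argue by induction on scales. Everything above remains valid with $d$ replaced by $d+\iota s^\gamma$, where $0<\iota\le\epsilon$. We use this envelope for every rescaled map.

For $z_0\in B_7$, the map $\phi'=\phi(z_0+\cdot/2)$ satisfies (H) for the rescaled coefficients. Its envelope obeys $d'(2s)\lesssim d(s)$. For $s<\frac14$ its homotopy at level $2s$ agrees with $\tilde\phi(s)$. The two frames differ by an orthogonal matrix independent of $s$. The derivatives of this matrix are bounded, by (3.3) at $s=\frac18$.

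Suppose (4.2) holds for all these maps $\phi'$. Then Lemma 5.1 and a partition of unity give $\|\dot w(s)\|_{U_{1/s}(B_7)}\le C_1s\,d(s)$ for $s<\frac14$, with $C_1$ independent of $\Lambda$. The range $s\ge\frac14$ follows from (3.3). So with $\Lambda=C_1$, (4.2) passes from the maps $\phi'$ to $\phi$.

It remains to start the induction. After $j$ rescalings, the derivatives of $\phi$ tend to zero uniformly as $j\to\infty$. Hence $s^{-1}\dot w(s)\to0$ in every $C^k$, uniformly in $s$. Thus (4.2) holds for large $j$, because of the term $\iota s^\gamma$. Induct back to $j=0$ and let $\iota\to0$. ∎

### 5.2 Proof of Proposition 2.1

Now $c\sim d$ and $\delta\sim\epsilon$, so (2.2) follows from (4.6). Let $\|X\|_{C^{k_0}}\le1$. By (3.2),
$$\Phi(\tilde\phi(s),X)=-\int_s^1\langle\mathfrak W(s),v(s')\rangle\frac{ds'}{s'},\qquad v=X^\alpha(\partial_\alpha\dot w+A_\alpha\dot w).$$
Put $\nu=1/s'$. By Lemmas 4.1 and 2.2(a), $v(s')$ and its scaled derivatives are $O(d(s'))$ in $V_\nu$. Subtracting $\chi_s*\mathfrak W(0)=0$, we find
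$$\mathfrak W(s)=\Box R+\partial_\alpha\mathcal C^\alpha+\int_0^s\chi_s*\dot{\mathcal N}(s'')\frac{ds''}{s''}-\int_s^1(1-\chi_s*)\dot{\mathcal N}(s'')\frac{ds''}{s''}.$$
Each of the four terms pairs with $v(s')$ to give $O(\epsilon\,d(s)d(s')(\nu s)^{1/4})$:

- For the first, use (4.3) and $\|\Box v\|_2\lesssim\nu^{3/2}d(s')$.
- For the second, use (5.2) and $\|\partial v\|_2\lesssim\nu\,d(s')$.
- For the third, use (4.7) with $k=0$.
- For the fourth, Taylor's formula writes $(1-\chi_s*)v$ as $s^2\partial^2$ of an average of translates of $v$. Use Lemma 2.2(b) and (4.7) with $k=2$.

Integrating in $s'$ gives $|\Phi(\tilde\phi(s),X)|\lesssim\epsilon\,d(s)^2$.

Next let $n=\bar\phi-\tilde\phi$. Since $n$ is normal, (3.4) gives $\partial\tilde\phi\cdot\partial n=-\partial^2\tilde\phi\cdot n=O(s^{-2}\mathsf o_s^4)$. Hence $|T[\bar\phi]-T[\tilde\phi]|\lesssim s^{-2}\mathsf o_s^4$. By (3.1) and (4.3), the integral of this bound is $O(\epsilon^2d(s)^2)$. We conclude that, for every mollifier,
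$$|\Phi(\chi_s*\phi,X)|\lesssim\epsilon\,d(s)^2. \tag{5.3}$$

Finally write $\Phi(u,X)=\int k^{\alpha\beta}\partial_\alpha u\cdot\partial_\beta u$ and expand at $u=\phi-\chi_s*\phi$. The two diagonal terms are 0 and the quantity in (5.3). In the cross term, move one factor $\chi^1_s*$ to the other side. This gives $\Phi(\chi_s^1*\phi,X)$ plus a commutator. By (5.1), the commutator contributes $O(s\,d(s)\,d(1))=O(s^{1-\gamma}d(s)^2)$. This proves (2.3). ∎

## 6. Proof of Theorem 1.1

### 6.1 Reduction to a point

It suffices to treat the future of $\Sigma$. Classical local existence and uniqueness give a largest relatively open past set $\mathcal U\subset J^+(\Sigma)$ that carries a smooth solution. Suppose $\mathcal U\ne J^+(\Sigma)$.

Causal pasts in $J^+(\Sigma)$ are compact. Minimizing a time function therefore gives a point $q_0\notin\mathcal U$ whose causal past otherwise lies in $\mathcal U$. Take $q_1$ slightly in the timelike future of $q_0$. The part of its past outside $\mathcal U$ lies in a small normal neighborhood of $q_0$. Let $q$ maximize the Lorentzian distance to $q_1$ on this part.

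Near $q$, the function $t=\operatorname{dist}(\cdot,q_1)-\operatorname{dist}(q,q_1)$ is smooth with timelike gradient, and $\{t>0\}\subset\mathcal U$. Complete it to coordinates with $q=0$ and $\mathbf g(0)=m$, and then replace $t$ by $t-|x|^2$. Near the origin, $\phi$ is now smooth on a neighborhood of $\{t\ge0\}\setminus\{0\}$. Note that $t$ decreases toward the singularity.

We assume that $\phi$ does not bubble at 0, and show that $0\in\mathcal U$.

Let $\mathbf X=e^{Ct}\partial_t$, and let $P[u]=-T[u]^\sharp\mathbf X$ be the energy current, so that $P^0\sim|\partial u|^2$. For large $C$ we have $-T[u]\cdot\nabla\mathbf X\ge0$. Let $E(t,S)$ be the flux of $P[\phi]$ through the part of a set $S$ at time $t$. Let $J_a$ be the solid light cone that opens from $(-a,0)$ toward increasing $t$. Then $E(t,J_a)$ is nondecreasing in $t$. Put
$$E_0=\lim_{t\to0}E(t,J_0).$$
For $t<t'$ we have $E(t,J_0)\le E(t,J_a)\le E(t',J_a)$. Letting $t\to0$, then $a\to0$, then $t'\to0$ gives
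$$\lim_{a\to0}\lim_{t\to0}E(t,J_a)=E_0. \tag{6.1}$$

Let $\phi_\tau=\phi(\tau\,\cdot)$. A *tangent measure* is a weak limit $G_{\alpha\beta}$ on $\{t>0\}$ of $\partial_\alpha\phi_{\tau_n}\cdot\partial_\beta\phi_{\tau_n}\,dz$, with $\tau_n\to0$. Put $T=G-\frac12(\operatorname{tr}_mG)\,m$. Then $T$ is divergence free. By (6.1), $G$ is supported in $\{|x|\le t\}$, and $T_{00}$ has time marginal $E_0\,dt$. Rescalings and weak limits of tangent measures are again tangent measures.

### 6.2 The energy lies on the light cone

This subsection adapts the argument of [ST2].

**Lemma 6.1.** *Let $\phi_n$ satisfy* (H) *with $g_n\to m$. Suppose $Y\phi_n\to0$ in $L^2(B_1)$ for a continuous timelike field $Y$. Then a subsequence converges in $H^1_{\rm loc}(B_1)$.*

*Proof.* Let $\phi_\infty$ be a weak limit, and let $\zeta\in C_c^\infty(B_1)$. The functions $\Box\phi_n$ are bounded in $L^\infty L^1$. Integration by parts and (2.2) give
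$$\int\zeta\,Q(\phi_n,\phi_n-\chi_s*\phi_n)=O(s^{1/4}).$$
Letting $n\to\infty$ and then $s\to0$, we find $\int\zeta\,Q(\phi_n-\phi_\infty,\phi_n-\phi_\infty)\to0$. The form $Q(u,u)+C|Yu|^2$ is positive definite for large $C$, so the convergence is strong. ∎

**Proposition 6.2.** *Every tangent measure has the form $G=\mathfrak m\,\xi\otimes\xi$, where $\xi=d(t-|x|)$ and $\mathfrak m\ge0$ is supported on $\{|x|=t\}$.*

*Proof. Step One.* Let $L=\partial_t+\partial_{|x|}$. Test $\operatorname{div}T=0$ with $\eta(t)f(t-|x|)\partial_t$. Here $f$ is nondecreasing, $f=O(a)$, $f'=1$ on $[0,a]$, and $f$ is constant beyond $2a$. We obtain
$$\int_{1\le t\le2,\ t-|x|\le a}T(\partial_t,L)\lesssim aE_0. \tag{6.2}$$
The density $T(\partial_t,L)$ controls the derivatives tangent to the cones $t-|x|=\text{const}$. So $G$ has the stated form on $\{|x|=t\}$. It remains to show that $G$ vanishes in the open cone $\mathcal K=\{|x|<t\}$. Suppose it does not.

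Let $\rho=(t^2-|x|^2)^{1/2}$ and $Y=\rho^{-1}(t\partial_t+x\cdot\partial_x)$. Direct calculation gives $T\cdot\nabla Y=\rho^{-1}G(Y,Y)$. Fix a smooth $b\ge0$ with integral 1 that is positive exactly on $(1,2)$, and put
$$\mathcal E(\tau)=\int_{\mathcal K}\tau^{-1}b(t/\tau)\,T(\partial_t,Y).$$
Let $Y_\iota$ be the translate of $Y$ with vertex $(-\iota,0)$. For $t\in[1,2]$,
$$T(\partial_t,Y_\iota)\lesssim(t-|x|+\iota)^{-1/2}T(\partial_t,L)+(t-|x|+\iota)^{1/2}T_{00}.$$
By (6.2), the region $t-|x|\le a$ contributes $O((a+\iota)^{1/2}E_0)$, uniformly over tangent measures. We may therefore test with $\eta(t)Y_\iota$ and let $\iota\to0$. This shows that $\mathcal E$ is bounded and nonincreasing, and that $\int_{\mathcal K}\rho^{-1}G(Y,Y)<\infty$.

Rescale $G$ toward the origin and pass to a limit $G'$. The last integral is scale invariant, so $G'(Y,Y)=0$ in $\mathcal K$. Also $\mathcal E(0+)>0$, and the region near the cone contributes uniformly little. Hence $G'\ne0$ in $\mathcal K$.

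*Step Two.* Let $\phi_n=\phi_{\tau_n}$ generate $G'$, with weak limit $\phi_\infty$. Choose compact sets $K_n$ exhausting $\mathcal K$ with $\int_{K_n}|Y\phi_n|^2\to0$. Along a subsequence, the maximal function of
$$t\mapsto\int\mathbf 1_{K_n}|Y\phi_n|^2dx$$
tends to zero at almost every $t_*$. Fix such a time, and let $\mathfrak e$ be a weak limit of $|\partial\phi_n(t_*)|^2dx$ on $\{|x|<t_*\}$. Choose $\epsilon_1>0$ so small that energy at most $\epsilon_1$ on a disc implies (H) on a smaller concentric ball, after rescaling.

Suppose first that $\mathfrak e$ has no atom of mass at least $\epsilon_1$. By Lemma 6.1, $\phi_n$ converges strongly near the open disc. So $\phi_\infty=f(x/t)$ is a weak solution there. This means that $f$ is weakly harmonic on the hyperbolic plane, and hence smooth [H].

In polar coordinates $(\varrho,\theta)$ on the Poincaré disc, finiteness of the wave map energy gives $\int(1-\varrho)^{-1}|f_\varrho|^2<\infty$. The Pohozaev identity $\int|\varrho f_\varrho|^2d\theta=\int|f_\theta|^2d\theta$ gives the same bound for $\nabla f$. So $\int|\nabla f|^2d\theta\to0$ along a sequence $\varrho\to1$. Therefore $f$ has constant trace, and its extension by that constant is weakly harmonic on $\mathbb R^2$. By [H] and unique continuation [Sa], $f$ is constant. Thus $G'=0$ near the open disc.

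This cannot happen for almost every $t_*$, since $G'\ne0$ in $\mathcal K$ and its time marginal is absolutely continuous. So for some $t_*$ there is an atom $x_*$ of mass at least $\epsilon_1$.

Choose a closed disc $D$ about $x_*$ with $\mathfrak e(D\setminus\{x_*\})<\epsilon_1/4$. Choose $r_n$ so that
$$\max_{x\in\frac12D}\int_{B(x,r_n)}|\partial\phi_n(t_*)|^2dx=\epsilon_1/2,$$
with the maximum attained at $x_n$. Then $r_n\to0$ and $x_n\to x_*$. The maps $\phi_n((t_*,x_n)+r_n\cdot)$ have small energy on unit discs at time 0. By the choice of $t_*$, their derivatives along the constant vector $Y(t_*,x_*)$ tend to zero in $L^2_{\rm loc}$.

Lemma 6.1 gives convergence in $H^1_{\rm loc}$ on a slab $|t|<c$. The limit has finite energy, is nonconstant by the local energy inequality, and is invariant along a timelike vector. It is therefore a bubble, contrary to our assumption. ∎

### 6.3 Exclusion of null concentration

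Let $\zeta$ be nonincreasing, equal to 1 on $[0,2]$ and to 0 on $[3,\infty)$. Take $\chi$ as in Proposition 2.1. For $0<\sigma\le1$ define the high frequency energy
$$y(\tau,x_0,\sigma)=\int\tau^{-1}b(t/\tau)\,\zeta(|x-x_0|/t)\,P^0[\phi-\chi_{\sigma\tau}*\phi]\,\mathrm{dvol}_{\mathbf g}\ge0 .$$
Let $\eta\ge0$ be supported in $[1,4]$ with $\eta'(t)=b(t)-\frac12b(t/2)$, and put $X=\eta(t/\tau)\zeta(|x-x_0|/t)\mathbf X$. In the definition of $\Phi$, the terms containing $\nabla\zeta$ and $\nabla\mathbf X$ are nonnegative. Hence
$$y(\tau,x_0,\sigma)\le y(2\tau,x_0,\sigma/2)+\Phi(\phi-\chi_{\sigma\tau}*\phi,X). \tag{6.3}$$

**Proposition 6.3.** $E_0=0$.

*Proof.* Take $x_0=0$ and set $H(\tau)=\int_0^1y(\tau,0,\sigma)\,d\sigma/\sigma$. This is nonnegative, and it is finite by smoothness. Integrating (6.3) gives
$$H(\tau)\le H(2\tau)-\int_{1/2}^1y(2\tau,0,\sigma)\frac{d\sigma}\sigma+\Psi(\tau),\qquad\Psi(\tau)=\int_0^1\Phi(\phi-\chi_{\sigma\tau}*\phi,X)\frac{d\sigma}\sigma .$$
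Tangent measures are singular, so $\partial\phi_\tau\rightharpoonup0$. The middle integral therefore tends to $E_0\log2$. We will show that $\Psi(\tau)\to0$. Then $E_0>0$ would force $H(2^{-j})\to-\infty$, which is impossible.

Let $\phi_n=\phi_{\tau_n}$ generate $G=\mathfrak m\,\xi\otimes\xi$, and work in the rescaled coordinates. The rescaled metrics and fields $X$ converge smoothly, and we suppress their index. For an even kernel $K\in C_c^\infty(B_{1/4})$ of integral 1, put
$$\Psi_n(K,X)=\int_0^1\Phi(\phi_n-K_\sigma*\phi_n,X)\frac{d\sigma}\sigma .$$

*Step One: the kernel does not matter.* We claim that $\Psi_n(K,X')-\Psi_n(K',X')\to0$ for any two such kernels and any smooth multiple $X'$ of $X$.

Write $\Phi(u,X')=\int k^{\alpha\beta}\partial_\alpha u\cdot\partial_\beta u$. Let $f_n\rightharpoonup0$ be $\partial\phi_n$ times a cutoff equal to 1 on the $\frac12$-neighborhood of the support of $X'$. The operators $[K_\sigma*,k]$ are compact on $L^2$, with norm $O(\sigma)$. So the difference equals $\langle kf_n,q(D)f_n\rangle+o(1)$, where
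$$q(\cdot)=\int_0^\infty\Big(\big(1-\hat K(\sigma\,\cdot)\big)^2-\big(1-\hat K'(\sigma\,\cdot)\big)^2\Big)\frac{d\sigma}\sigma$$
is smooth, even and homogeneous of degree zero.

At each frequency, the H-measure [Ta] of a sequence of gradients is a nonnegative multiple of the tensor square of that frequency. Since $G=\mathfrak m\,\xi\otimes\xi$, it is concentrated on frequencies parallel to $\xi$. The difference therefore tends to $-\int q(\xi)\,T\cdot\nabla X'$. Now $T^\sharp=\mathfrak m\,L\otimes L$, and $q(\xi)$ depends only on $x/|x|$, so $Lq(\xi)=0$. The limit is thus $-\int T\cdot\nabla(q(\xi)X')=0$.

*Step Two: boosts.* Fix a large $\Gamma$ and a small $\sigma_1$. Near a point $(t_j,t_j\omega_j)$ of the cone with $t_j\in[1,4]$, use the coordinates
$$\big(t'-x_1',\ x_2',\ t'+x_1'\big)=10^3\big(\Gamma^2(t-x\cdot\omega_j),\ \Gamma x\cdot\omega_j^\perp,\ t+x\cdot\omega_j-2t_j\big).$$
They differ from the old coordinates by a Poincaré transformation and a dilation by $10^3\Gamma$. Let $B^j_r$ denote balls in these coordinates.

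A partition of unity in the variables $(t,\Gamma\arg x,\Gamma^2(t-|x|))$ gives $X=X^0+\sum_{j\ge1}X^j$. Here $X^0$ is supported away from the cone, $X^j$ is supported in $B_1^j$, and the sets $B^j_{100}$ have overlap bounded independently of $\Gamma$.

Near the support of $X^0$ the energy tends to zero. Hence $\Psi_n(\chi,X^0)\to0$ by Step One, (2.3) and (2.1).

On $B^j_{100}$ the new components of $\xi$ are $O(\Gamma^{-2})$, while $dz'\sim\Gamma^3dz$. Therefore
$$\limsup_n\int_{B^j_{50}}|\partial'\phi_n|^2dz'\lesssim\Gamma^{-1}\mathfrak m(B^j_{100}).$$
By the local energy inequality, (H) holds in these coordinates for large $n$, with $\epsilon\lesssim_{E_0}\Gamma^{-1/2}$.

The new components of $X^j$ are $O(\Gamma^2)$ in $C^{k_0}$. The original $\Phi$ is $(10^3\Gamma)^{-1}$ times the one for the dilated metric. Let $K^j$ be the kernel $\chi_{\sigma_1}$ of the new coordinates. Then (2.3) and (2.1) give
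$$\limsup_n|\Psi_n(K^j,X^j)|\lesssim_{E_0}\big(\Gamma^{-1/2}+\sigma_1^{1/2}\big)\cdot\Gamma^{-1}\cdot\Gamma^2\cdot\Gamma^{-1}\mathfrak m(B^j_{100}).$$
By Step One we may replace $K^j$ by $\chi$. Summing in $j$ gives $\limsup|\Psi(\tau_n)|\lesssim_{E_0}\Gamma^{-1/2}+\sigma_1^{1/2}$. Let $\Gamma\to\infty$ and $\sigma_1\to0$. ∎

### 6.4 Continuation

By (6.1) and Proposition 6.3, the energy on slices is as small as we wish near the origin. Choose $r_1$ so small that (H) holds, after rescaling, on all the balls used below. For $\iota>0$ define
$$M_\iota=\sup\Big\{\frac{y(\tau,x_0,\sigma)}{\sigma^{2\gamma}+\iota/\tau}:\ \tau\le r_1,\ |x_0|\le r_1,\ \sigma\le1\Big\}<\infty .$$
Fix a small $\sigma_0$. The quotient is bounded independently of $\iota$ if $\sigma\ge\sigma_0$. By smoothness, the same holds if $\tau\ge r_1/100$ or $|x_0|\ge r_1/2$.

In the remaining case, cover the support of $X$ in (6.3) by $O(1)$ balls of radius $\tau/100$, and rescale each to $B_1$. By the definition of $M_\iota$,
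$$\mathcal Y(s):=\|\partial(\phi-\chi_s*\phi)\|_{L^2(B_{25})}\lesssim M_\iota^{1/2}(s^{2\gamma}+\iota/\tau)^{1/2}.$$
Poincaré's inequality gives $s^{-1}\|\mathsf b_s\|_2\lesssim\mathcal Y(s)+s\|\partial^2\chi_s*\phi\|_2$. We telescope the last term with the identity
$$\chi_s*\phi-\chi_{2s}*\phi=\chi_s*(\phi-\chi_{2s}*\phi)-\chi_{2s}*(\phi-\chi_s*\phi).$$
This yields $s^{-1}\|\mathsf b_s\|_2\lesssim s+\sum_{j\ge0,\,2^js\le1}2^{-j}\mathcal Y(2^js)$, and hence $d(s)^2\lesssim(M_\iota+1)(s^{2\gamma}+\iota/\tau)$. By (6.3) and (2.3), the quotient is at most
$$2^{-2\gamma}M_\iota+C(\epsilon+\sigma_0^{1/2})(M_\iota+1).$$
For small $\epsilon$ and $\sigma_0$, it follows that $M_\iota$ is bounded uniformly in $\iota$. Thus $y(\tau,0,\sigma)\lesssim\sigma^{1/5}$.

Locally in $\{1<t<2,\ |x|<2t\}$, the functions $\partial\phi_\tau$ are therefore bounded in $B^{1/10}_{2,\infty}$. They tend to zero in $L^2$, so they tend to zero in $H^{1/20}$. By Fubini's theorem there are times $\tau\to0$ at which $\partial\phi_\tau(1,\cdot)\to0$ in $H^{1/20}(|x|<1.9)$. After a cutoff in a chart of $N$, these data are small in $H^{21/20}\times H^{1/20}$.

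We now use [GJT, Theorem 1.2 and Section 1.3]. If $1<s\le2$ and the metric is smooth and close to $m$, then small data in $H^s\times H^{s-1}$ have a solution on a unit time interval, and higher regularity persists. After a fixed rescaling, this shows that $\phi$ extends smoothly to the domain of dependence of $\{t=\tau,\ |x|<\frac32\tau\}$.

That domain contains a neighborhood of 0. Adjoining it to $\mathcal U$ contradicts maximality, and Theorem 1.1 is proved. ∎

*Proof of Corollary 1.2.* For closed targets, (a) is immediate. For a cover, project the data and lift the solution.

For (b), the flux of the conserved energy current through a small spacelike disc in $\mathcal U$ is at most the initial energy. A harmonic sphere is conformal. So the stress tensor of a bubble is its rest energy density times $Y\otimes Y$, where $Y$ is a unit timelike vector. Its total flux is therefore at least its rest energy, which contradicts the hypothesis. ∎

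## 7. Proof of the remaining estimates

We prove Proposition 2.3. All norms are taken on a fixed bounded region.

### 7.1 Plane waves

For $\omega\in\mathbb S^1$, let $\vartheta_\omega$ solve
$$Q(\vartheta_\omega,\vartheta_\omega)=0,\qquad\vartheta_\omega(0,x)=x\cdot\omega,\qquad\partial_t\vartheta_\omega<0 .$$
It differs from $x\cdot\omega-t$ by $O(\epsilon)$, with many derivatives in $(z,\omega)$. For $f\in\mathfrak h=L^2(\{|\rho|\ge1\}\times\mathbb S^1,|\rho|\,d\rho\,d\omega)$ put
$$Wf(z)=\iint e^{i\rho\vartheta_\omega(z)}f(\rho,\omega)\,|\rho|\,d\rho\,d\omega .$$
If $f$ depends on $t$, we evaluate it at the time of $z$. At each time $W$ is bounded from $\mathfrak h$ to $L^2_{\rm loc}$ [St, Chapter IX]. Amplitudes that are smooth in $z$ can be inserted by expanding them in Fourier series.

By Lax's construction [La], the free waves with data $(e^{ix\cdot\xi},0)$ and $(0,\langle\xi\rangle e^{ix\cdot\xi})$ have the form
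$$\sum_\pm m_\pm(z,\xi)\,e^{\pm i|\xi|\vartheta_{\pm\xi/|\xi|}(z)} .$$
The amplitudes absorb the remainder, and they are bounded in $C^{20}_z$ uniformly in $\xi$. Frequencies $|\xi|\le1$ can be relabelled by changing the amplitude.

Expand $m_\pm$ in Fourier series in $z$. A function with a profile in $V^2(\mathcal H_\lambda)$ then becomes a sum
$$\sum_{n\in\mathbb Z^3,\ j\ge0}\langle n\rangle^{-10}2^{-6j}e^{in\cdot z/10}\,Wf_{n,j}. \tag{7.1}$$
The $f_{n,j}$ are bounded in $V^2(\mathfrak h)$ and supported in $|\rho|\lesssim2^j\lambda$. The same holds for $U^2$, and the decomposition commutes with mollification of the profile. It therefore suffices to treat single terms.

For an arc $I$, let $f_I$ be the restriction of $f$ to $\omega\in I$. Fix a small dyadic angle $\theta_0$.

**Lemma 7.1.** *Let $I$ be an arc of length $\theta\lesssim\theta_0$. Put $S(\omega)=\vartheta_\omega(z)-\vartheta_\omega(z')$, and let $\Theta_\pm(z,z')$ be its maximum and minimum on $I$. Let $\mathbf k=\iint e^{i\rho S}\beta\,|\rho|\,d\rho\,d\omega$, where $\beta$ is a bump function adapted to $\{|\rho|\sim\mu\}\times I$. Then*
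$$|\mathbf k(z,z')|\lesssim\mu^2\theta\,\langle\mu\theta^2(t-t')\rangle^{-1/2}\sum_\pm\langle\mu\Theta_\pm\rangle^{-2}. \tag{7.2}$$
*If $J$ is an arc of length $O(\theta)$ at distance $\gtrsim\theta$ from $I$, then for $f\in\mathfrak h$,*
$$\sup_z\int\mu\langle\mu\Theta_\pm\rangle^{-2}|Wf_J(z')|^2dz'\lesssim\theta^{-2}\|f_J\|^2. \tag{7.3}$$

*Proof.* Let $D=|z-z'|$. Comparison with the flat phase gives $|S^{(k)}|\lesssim D$ and $|S|+|S'|+|S''|\sim D$. Divide $I$ smoothly into arcs of length $\ell=\min(\theta,(\mu D)^{-1/2})$ with centers $\omega_j$. On each arc, the phase is linear in $(\rho,\rho(\omega-\omega_j))$ up to an error with bounded rescaled derivatives. The arc therefore contributes $O(\mu^2\ell\,\Xi_j^{-6})$, where
$$\Xi_j=1+\mu|S(\omega_j)|+\mu\ell|S'(\omega_j)| .$$
It suffices to show that $\sum_j\Xi_j^{-2}\lesssim1$ and $\mu\min_\pm|\Theta_\pm|\lesssim\Xi_j^2$. Both are clear if $\ell=\theta$. Otherwise $\mu\ell^2D=1$, and since $\theta_0$ is small there are two cases.

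- If $|S|+|S'|\gtrsim D$ throughout $I$, then $\Xi_j\gtrsim1/\ell$. Both claims follow.
- If $|S''|\sim D$ throughout $I$, the numbers $\mu\ell S'(\omega_j)$ are uniformly separated. By convexity or concavity, one of $\Theta_\pm$ is within $O(S'(\omega_j)^2/D)$ of $S(\omega_j)$. Again both claims follow.

This proves (7.2).

For (7.3), note that $\Theta=\Theta_\pm(z,\cdot)$ is Lipschitz, with $d\Theta=-d\vartheta_{\omega(z')}$ almost everywhere for some $\omega(z')\in I$. Put $u=W(f/i\rho)$. By the eikonal equation, $u$, $\partial u$ and $\Box u$ are $O(\|f\|)$ in $L^2$. The energy identity with a cutoff of the multiplier $\arctan(\mu\Theta)\partial_t$ gives
$$\int\mu\langle\mu\Theta\rangle^{-2}|du\wedge d\vartheta_{\omega(z')}|^2dz'\lesssim\|f\|^2. \tag{7.4}$$

The map $f\mapsto du\wedge d\vartheta_\omega$ is $W$ with the amplitude $\varpi=d\vartheta_{\omega'}\wedge d\vartheta_\omega$, where $\omega'$ is the variable of integration. We have $|\varpi|\sim|\omega-\omega'|$. So $\theta\varpi/|\varpi|^2$ is smooth at scale $\theta$ in $\omega'\in J$, uniformly in $z'$ and $\omega\in I$. Expand it in a Fourier series in $\omega'/\theta$. This bounds $\theta|Wf_J|$ by a rapidly convergent sum of terms $|du\wedge d\vartheta_\omega|$, formed from modulations of $f_J$. Now apply (7.4). ∎

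By (7.2), $TT^*$ and the Hardy–Littlewood–Sobolev inequality, we get $\|Wf\|_{L^4L^\infty}\lesssim\lambda^{3/4}\|f\|$ for constant $f$ supported in $|\rho|\lesssim\lambda$. A step function with $K$ steps loses $K^{1/4}$, so the bound extends to $V^2$. The same argument gives, for any family of disjoint arcs,
$$\Big\|\Big(\sum_I\|Wf_I\|_{L^\infty_x}^2\Big)^{1/2}\Big\|_{L^4_t}\lesssim\lambda^{3/4}\|f\|_{V^2}. \tag{7.5}$$
Interpolation with $L^\infty L^2$ proves (2.6).

### 7.2 Bilinear estimates

For dyadic $\theta<\theta_0$, let $\mathcal W_\theta$ be the set of pairs of nonadjacent dyadic arcs of length $\theta$ whose parents are adjacent. For $\theta=\theta_0$ take all nonadjacent pairs. Equal arcs count as adjacent.

**Lemma 7.2.** *If $f$ is supported in $|\rho|\lesssim\mu$, then*
$$\Big\|\sum_{(I,J)\in\mathcal W_\theta}|Wf_I|\,|Wf'_J|\Big\|_2\lesssim(\mu/\theta)^{1/2}\|f\|_{U^2}\|f'\|_{V^2}.$$

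*Proof.* We may assume that $f$ is constant and supported in $|\rho|\sim\mu$, and that $f'$ has $K$ steps $f'^{(i)}$ of norm at most 1. By the step decomposition of $V^2$, it suffices to prove the bound $(\mu/\theta)^{1/2}K^{1/4}\|f\|$.

Linearize the absolute values and use $TT^*$ in $f$. The resulting kernel is bounded by
$$\sum_{(I,J)}|Wf'_J(z)|\,|\mathbf k_I(z,z')|\,|Wf'_J(z')|,$$
where $\mathbf k_I$ is the kernel of Lemma 7.1 for a slight enlargement of $I$.

Consider first the part $\mu\theta^2|t-t'|\le K$. We have $\sum_J\|Wf'_J(t)\|_{L^2_x}^2\lesssim1$ at each time. So this part has operator norm at most
$$\int_{\mu\theta^2|\tau|\le K}\mu^2\theta\langle\mu\theta^2\tau\rangle^{-1/2}d\tau\lesssim\frac\mu\theta K^{1/2}.$$
For the rest, use Schur's test, (7.2), and (7.3) for each step. Its norm is at most
$$\sum_{(I,J)}\sup_z\int_{\mu\theta^2|t-t'|>K}|\mathbf k_I|\,|Wf'_J|^2dz'\lesssim\frac\mu\theta K^{-1/2}\sum_{J,i}\|f'^{(i)}_J\|^2\lesssim\frac\mu\theta K^{1/2}. \qquad∎$$

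The symbol $Q(\vartheta_\omega,\vartheta_{\omega'})=-\frac12Q(\vartheta_\omega-\vartheta_{\omega'},\vartheta_\omega-\vartheta_{\omega'})$ vanishes to second order on the diagonal. Let $f$ and $f'$ be unit vectors of $U^2$ and $V^2$, with frequencies $\lesssim\mu$ and $\lesssim\mu'$. Consider the part of $Q(Wf,Wf')$ in which both derivatives fall on the phases. Let $Q_{\le\theta}$ be its restriction to adjacent arcs of length $\theta$, with no restriction when $\theta=1$. Separating variables by Fourier series on each pair in $\mathcal W_{\theta'}$, we obtain from Lemma 7.2
$$\|Q_{\le\theta}\|_2\lesssim\sum_{\theta'\le\theta}\mu\mu'\theta'^2(\mu/\theta')^{1/2}\lesssim\mu^{3/2}\mu'\theta^{3/2}. \tag{7.6}$$

In place of modulation cutoffs we use a $K$-functional, as in the curved $X^{s,b}$ spaces of [GJT]:
$$\mathbf K(M,G)=\inf_{G'\in H^2_{\rm comp}}\big(\|G-G'\|_2+M^{-1}\|\Box G'\|_2\big).$$

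**Lemma 7.3.** *Let $h$ be admissible, and let $a,a'$ have unit profiles in $U^2(\mathcal H_\mu)$ and $V^2(\mathcal H_{\mu'})$. For $0<M\le(\mu+\mu')^2$,*
$$\mathbf K(M,haa')\lesssim\mu^{3/4}\mu'^{1/4}M^{-1/4}.$$
*For $M\le1$ one may take $G'=0$.*

*Proof.* By (7.1) we may take $a=Wf$ and $a'=Wf'$, absorbing the exponentials into $h$. Put
$$n=\min(\mu,\mu'),\qquad\bar\mu=\mu+\mu',\qquad\sigma=M/\bar\mu\le\bar\mu .$$
The desired bound is comparable to $\mathcal T=\mu^{1/2}(n/\sigma)^{1/4}$, and $\mathcal T\ge n^{3/4}\sigma^{-1/4}$. If $\sigma\le1$, take $G'=0$ and use $\|aa'\|_{L^4L^2}\lesssim n^{3/4}$.

If $1<\sigma\le\theta_0^2n$, choose a dyadic $\theta\sim(\sigma/n)^{1/2}$. Set
$$G=\sum Wf_I^\sigma\,Wf_J'^\sigma,$$
where the sum runs over adjacent arcs of length $\theta$. For larger $\sigma$, put $\theta=1$ and $G=Wf^\sigma\,Wf'^\sigma$.

The nonadjacent pairs, when there are any, contribute $O((\mu/\theta)^{1/2})=O(\mathcal T)$ to $\|aa'-G\|_2$, by Lemma 7.2. For the adjacent pairs, apply Cauchy–Schwarz in frequency to the factor of lower frequency. At each time this gives
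$$\Big\|\sum Wf_I\,Wf'_J\Big\|_{L^2_x}\lesssim n\theta^{1/2}\|f(t)\|\,\|f'(t)\|. \tag{7.7}$$
By (2.5), the mollification therefore costs $n\theta^{1/2}\sigma^{-1/2}\lesssim\mathcal T$. Thus $\|aa'-G\|_2\lesssim\mathcal T$.

In $\Box G$, the terms quadratic in the gradient of a single phase vanish. The mixed term is $2Q_{\le\theta}$, which is $O(M\mathcal T)$ by (7.6). Every other term has at most one factor $\rho$ or $\rho'$. By (7.7) and (2.5), these terms are $O(\bar\mu\sigma^{1/2}n\theta^{1/2})=O(M\mathcal T)$.

Finally, (7.5) gives $\|G\|_{L^4L^2}+\bar\mu^{-1}\|\partial G\|_{L^4L^2}\lesssim n^{3/4}$. Let $h_\sigma$ be $h$ mollified at scale $1/\sigma$. For $k=1,2$,
$$\|h-h_\sigma\|_{L^4L^\infty}+\sigma^{-k}\|\partial^kh_\sigma\|_{L^4L^\infty}\lesssim\sigma^{-1/4}.$$
Hölder's inequality now shows that $G'=h_\sigma G$ gives the required bound. ∎

### 7.3 Proof of (2.7)

The norms of $U_\mu$ and $V_{\mu'}$ decrease when $\mu$ and $\mu'$ increase. Multiplying both frequencies by the same factor, we may assume $\nu+\nu'\le\bar\mu=\mu+\mu'$. Put $G=haa'$ and $\mathcal P=\mu^{3/4}\mu'^{1/4}$. By (2.6),
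$$\|G\|_{L^4L^2}\lesssim\mathcal P\bar\mu^{-1/4}.$$

If $\nu<\nu'$, replace $b'$ by $b'^\nu$. By (2.4), the error is at most
$$\|G\|_{L^4L^2}\|\partial b\|_{L^4L^\infty}\|\partial(b'-b'^\nu)\|_2\lesssim\mathcal P\bar\mu^{-1/4}\nu^{5/4}\nu',$$
which is acceptable. In all cases we now have $\|\Box b'\|_2\lesssim\nu'\nu^{1/2}$ and $\|\Box b\|_2\lesssim\nu^{3/2}$.

We use the identity
$$2Q(b,b')=\Box(bb')-b\,\Box b'-b'\,\Box b .$$
By (2.6), the last two terms contribute
$$\mathcal P\bar\mu^{-1/4}\big(\nu^{5/4}\nu'+\nu^{3/2}\nu'^{3/4}\big)\lesssim\mathcal P\nu^{5/4}\nu'^{3/4}.$$

For the first term we need the bound
$$\|\Box(bb')\|_2\lesssim\nu^{3/2}\nu'. \tag{7.8}$$
Since $\|b\|_\infty\lesssim\nu$ and $\|b'\|_\infty\lesssim\nu'$, it suffices to bound $Q(b,b')$. Replace $b$ by $b^\nu$, and replace $b'$ by $b'^{\nu'}$ if $\nu'\le\nu$. By (2.4), the gradients of the differences are $O(\nu^{3/2})$ and $O(\nu'^{3/2})$ in $L^2L^\infty$, so the errors obey (7.8). For the mollified functions use (7.1). The main term is bounded by (7.6) with $\theta=1$. Terms with a derivative on a profile or on a smooth factor are bounded by (7.7) and (2.5). This proves (7.8).

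Apply Lemma 7.3 to $bb'$ for dyadic $1\le M\le\nu\nu'$, with $h$ a cutoff. Take successive differences of the approximations, starting from 0 and ending with $bb'$ itself, as (7.8) allows. We obtain
$$bb'=\sum_{M\lesssim\nu\nu'}G_M,\qquad\|G_M\|_2+M^{-1}\|\Box G_M\|_2\lesssim\nu^{3/4}\nu'^{1/4}M^{-1/4}.$$
Since $\Box$ is symmetric,
$$\Big|\int G\,\Box G_M\Big|\le\mathbf K(M,G)\big(M\|G_M\|_2+\|\Box G_M\|_2\big)\lesssim\mathcal P\nu^{3/4}\nu'^{1/4}M^{1/2}.$$
The sum over $M$ is $O(\mathcal P\nu^{5/4}\nu'^{3/4})$. This completes the proof of Proposition 2.3. ∎
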